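\documentclass[10pt, reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
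\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\labelenumi}{\roman{enumi})}

\begin{document}

\title[Kato's problem on noncommutative tori]
{Kato's square root problem for divergence operators on noncommutative tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kato's square root property holds for all elliptic divergence
operators on the noncommutative torus $\T^d_\theta$ if and only if $\theta$ is
rational, and on the noncommutative Euclidean space $\R^d_\theta$ if and only if
$\theta=0$. In the remaining cases it fails for generic continuous
coefficients, even for scalar ones close to $1$. It is restored by the modulus
of continuity $1/\log\log(1/t)$, and this modulus is optimal.
\end{abstract}

\maketitle

\section{Introduction}

The square root of an elliptic operator $A=-\nabla\cdot\mu\nabla$ on $\R^d$ has
the domain $H^1$, even if the coefficients are complex and merely bounded and
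measurable. This is the solution of Kato's square root problem, see
\cite{AHLMT}, and \cite{AHMT,BM} for systems and vector bundles. For operators
which are induced by general coercive forms the corresponding statement is
false \cite{McI72}.

Noncommutative tori and noncommutative Euclidean spaces lie between these two
situations. Their gradient, Laplacian and $L^2$-Sobolev spaces are unitarily
equivalent to the classical ones. Only the multiplication is deformed, by
means of an antisymmetric matrix $\theta$. Elliptic operators on these spaces
go back to Connes \cite{Con}, and by now one has a pseudodifferential calculus
\cite{HLP}, Laplace--Beltrami operators \cite{HP} and a Calder\'on--Zygmund
theory, including elliptic $L^p$ regularity \cite{GJP}. The elliptic theory in
these works concerns smooth coefficients. Whether the square root theorem for
non-smooth coefficients survives the deformation has, as far as we know, not
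been decided. We answer this question for every $\theta$.

Our first main result is that the answer depends on the arithmetic of $\theta$
(cf.\ Corollary~\ref{c-dicho}). On the torus it is positive if all entries of
$\theta$ are rational, and negative otherwise. On Euclidean space it is
negative for every $\theta\neq0$. The failure is the typical behavior: for a
generic continuous coefficient neither of the spaces $\dom(A^{1/2})$ and $H^1$
contains the other (Theorem~\ref{t-fail}). Kato's related question, whether the
square root of a selfadjoint operator depends Lipschitz continuously on the
coefficients, then also has a negative answer (Theorem~\ref{t-perturb}).

Secondly, we determine how much continuity repairs the defect. If the modulus
of continuity of $\mu$ is $O(1/\log\log(1/t))$, then the square root property
holds for all $\theta$ (Theorem~\ref{t-loglog}). The counterexamples exist for
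every modulus which is larger than this one by a factor tending to infinity.
For almost all $\theta$ the two results together characterize the admissible
moduli.

Let us describe the method. Conjugation with $S=(1-\Delta)^{1/2}$ turns the
form of $A+1$ into a bounded, coercive operator $B$. We prove that the square
root property is equivalent to the existence of a bounded triangular
factorization of $B$ along the dyadic spectral subspaces of $S$
(Theorem~\ref{t-criterion}). Gaussian elimination for a perturbation of the
identity of size $\epsilon$, spread over $N$ dyadic blocks, costs a factor of
at most $N^{C\epsilon}$. There are about $\log(1/t)$ blocks below the frequency
$1/t$, and this explains the double logarithm. In the opposite direction, an
irrational rotation has arbitrarily high towers of disjoint intervals. Giving
each floor of such a tower its own dyadic frequency, one obtains a bounded
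coefficient which couples the dyadic blocks by any prescribed contraction.

Several ingredients come from earlier work. The combination of a lacunary
diagonal matrix, the Hilbert matrix and holomorphic dependence on a parameter
is the mechanism of McIntosh's abstract counterexamples \cite{McI72,McI84}.
The logarithmic growth of triangular truncation is classical \cite{KP}, and it
is known to obstruct dimension free bounds for matrix valued paraproducts
\cite{NPTV,Mei}. Factorization along a chain of projections is due to Gohberg
and Krein \cite{GK}. The projections $\Pi_j$ of Section~\ref{sec-factor} have
counterparts in numerical homogenization \cite{MP,Owh}. Functions with
disjoint translates under the rotation were used by Rieffel \cite{Rie} to
construct projections.

Section~\ref{sec-factor} contains the factorization criterion,
Section~\ref{sec-pos} the positive results and Section~\ref{sec-neg} the
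negative ones. We close with examples in Section~\ref{sec-ex} and some remarks
in Section~\ref{sec-rem}.

\section{Notation and general assumptions}

The following data are fixed in the whole paper.
\begin{itemize}
\item $d\ge2$, and $G$ is either $\Z^d$ with the counting measure or $\R^d$
with the Lebesgue measure. We put $H:=L^2(G)$.
\item $\theta$ is a real, antisymmetric $d\times d$ matrix. We call it
\emph{rational} if all its entries are rational.
\end{itemize}
For $\eta\in G$ we define a unitary operator on $H$ by
\[
(U_\eta f)(\xi):=\e^{\pi\ii\,\eta\cdot\theta\xi}f(\xi-\eta),
\qquad\text{so that}\qquad
U_\eta U_\zeta=\e^{\pi\ii\,\eta\cdot\theta\zeta}U_{\eta+\zeta}.
\]
Finite linear combinations of the $U_\eta$ are called \emph{polynomials}, and
$\cM$ is the von Neumann algebra which they generate. This is
$L^\infty(\T^d_\theta)$ if $G=\Z^d$ and $L^\infty(\R^d_\theta)$ if $G=\R^d$. By
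Plancherel's theorem, $H$ is the corresponding noncommutative $L^2$ space,
written in Fourier variables, and $\cM$ acts on it by left multiplication, see
\cite{MSX1,MSX2}.

The gradient is $\nabla u:=(\ii\xi_lu)_{l=1}^d$, with the domain
$H^1:=\{u:\langle\xi\rangle u\in H\}$ and with values in
$\mathbf H:=L^2(G;\C^d)$. Here $\langle\xi\rangle:=(1+|\xi|^2)^{1/2}$. The
translation $\alpha_s$, $s\in\R^d$, is the multiplication by
$\e^{\ii s\cdot\xi}$; one has
$\alpha_sU_\eta\alpha_{-s}=\e^{\ii s\cdot\eta}U_\eta$. The modulus of
continuity of a bounded operator $Z$ on $H$ or on $\mathbf H$ is
\[
\omega_Z(t):=\sup_{|s|\le t}\|\alpha_sZ\alpha_{-s}-Z\|,\qquad t>0.
\]
It is a subadditive function of $t$.

By a \emph{modulus} we mean a concave, nondecreasing function
$\omega:\left]0,\infty\right[\to\left]0,\infty\right[$. We denote by
$\cC^\omega\subseteq\cM$ the closure of the polynomials in the norm
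\[
\|x\|_\omega:=\|x\|+\sup_{t>0}\omega_x(t)/\omega(t).
\]
This is a Banach $*$-algebra. The choice $\omega\equiv1$ is allowed and gives
the $C^*$-algebra generated by the $U_\eta$, which for $G=\Z^d$ is
$C(\T^d_\theta)$.

Finally, $\cL(X)$ is the space of bounded operators on $X$, and $c,C$ are
positive constants which may change from line to line.

\section{Preliminaries}

In this section we define the operator and quote the two results on square
roots that we need. We call $\mu\in\cL(\mathbf H)$ \emph{elliptic} if it is
coercive, that is, $\Re\langle\mu F,F\rangle\ge\gamma\|F\|^2$ for some
$\gamma>0$ and all $F\in\mathbf H$. The case of main interest is
$\mu\in\cM^{d\times d}$. An element $x\in\cM$ is identified with the
\emph{scalar} coefficient $\operatorname{diag}(x,\dots,x)$.

\begin{definition}
For elliptic $\mu$, let $A=A_\mu=-\nabla\cdot\mu\nabla$ be the operator on $H$
which is induced by the form $\langle\mu\nabla u,\nabla v\rangle$ on $H^1$. We
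say that $A$ has the \emph{square root property} if $\dom(A^{1/2})=H^1$.
\end{definition}

Let $S$ be the multiplication by $\langle\xi\rangle$, so that $\dom(S)=H^1$,
and let $\rho:H\to\mathbf H$ be the multiplication by $\xi/\langle\xi\rangle$.
Then
\begin{equation}\label{e-B}
A+1=SBS\qquad\text{with}\qquad B:=S^{-2}+\rho^*\mu\rho .
\end{equation}
Since $S^{-2}+\rho^*\rho=1$, the operator $B\in\cL(H)$ is coercive. Recall that
$A^{1/2}$ and $(A+1)^{1/2}$ have the same domain.

\begin{proposition}[Kato, Lions \cite{Kat61,Kat62,Lio}]\label{p-interpol}
Let $L$ be an invertible, m-accretive operator on a Hilbert space $H$, and let
$\dom(L)$ carry the norm $\|L\cdot\|$. Then
$\dom(L^{1/2})=(H,\dom(L))_{\frac12,2}$, and the interpolation norm is
equivalent to $\|L^{1/2}\cdot\|$ with absolute constants. Moreover, $\dom(L)$
is a core for $L^{1/2}$ and $(L^{1/2})^*=(L^*)^{1/2}$.
\end{proposition}

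\begin{proposition}[\cite{AHLMT,AHMT}; for the torus see \cite{BM}]\label{p-kato}
Let $M$ be $\R^d$ or the ordinary flat torus $\T^d$, let $n\ge1$, and let $a$
be a bounded, measurable function on $M$ with values in the complex matrices
of size $n(1+d)$. Suppose that the form
$\int_Ma\,(u,\nabla u)\cdot\overline{(v,\nabla v)}\,\dd x$ is coercive on
$H^1(M;\C^n)$. Then the square root of the induced operator has the domain
$H^1(M;\C^n)$.
\end{proposition}

\section{Square roots and triangular factorization}\label{sec-factor}

Here $S\ge1$ may be any selfadjoint operator on a Hilbert space $H$, and $B$ is
any bounded operator with $\Re\langle Bf,f\rangle\ge\gamma\|f\|^2$, $\gamma>0$.
We abbreviate $SBS$ by $L$. This operator is invertible and m-accretive, and
$L^*=SB^*S$. Put
\[
P_j:=1_{[2^j,\infty[}(S),\qquad Q_j:=P_j-P_{j+1},
\]
so that $P_j=1$ for $j\le0$. The \emph{entries} of $Z\in\cL(H)$ are the
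operators $Q_jZQ_k$, $j,k\ge0$. We say that $Z$ has \emph{band width} $b$ if
they vanish for $|j-k|>b$. We will often use that an array with only one
nonzero diagonal defines an operator whose norm is the supremum of the norms
of its entries.

\begin{definition}
An operator $Y\in\cL(H)$ is \emph{lower triangular} if $YP_j=P_jYP_j$ for all
$j$, and $X\in\cL(H)$ is \emph{upper triangular} if $P_jX=P_jXP_j$ for all $j$.
An operator is \emph{factorizable} if it equals $XY$, where $X$ and $Y$ are
invertible, $X^{\pm1}$ are upper triangular and $Y^{\pm1}$ are lower triangular.
\end{definition}

The compression $P_jBP_j$ is invertible on $P_jH$. Let $G_j$ be its inverse,
extended by zero to $(1-P_j)H$, and put $\Pi_j:=G_jB$. Thus $\Pi_jf$ is the
unique $g\in P_jH$ with $P_jB(f-g)=0$. From this one reads off
\begin{equation}\label{e-Pi}
\Pi_jP_j=P_j,\qquad P_jB(1-\Pi_j)=0,\qquad \Pi_k\Pi_j=\Pi_k\quad(k\ge j).
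\end{equation}
Moreover, $\Pi_0=1$ and $\|\Pi_jf\|\le\gamma^{-1}\|P_jBf\|\to0$ for
$j\to\infty$. We define
\[
W_Bf:=\sum_{j\ge0}Q_j\Pi_jf,
\]
and we put $\|W_Bf\|:=\infty$ if this orthogonal series diverges. The aim of
this section is the following theorem.

\begin{theorem}\label{t-criterion}
An element $u\in\dom(S)$ belongs to $\dom(L^{1/2})$ if and only if
$\|W_BSu\|<\infty$. In this case
\begin{equation}\label{e-norm}
c\|W_BSu\|\le\|L^{1/2}u\|\le C\|W_BSu\|,
\end{equation}
where $c,C$ depend only on $\gamma$ and $\|B\|$. Furthermore, the following
assertions are equivalent.
\begin{enumerate}
\item $\dom(L^{1/2})=\dom(S)$.
\item $W_B$ and $W_{B^*}$ are bounded.
\item $B$ is factorizable.
\end{enumerate}
If they hold, one may take $Y=W_B$ and $X=BW_B^{-1}$ as the factors, and
\begin{equation}\label{e-Winv}
W_B^{-1}Q_j=(1-\Pi_{j+1})Q_j .
\end{equation}
\end{theorem}

\begin{remark}\label{r-dual}
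We recall a duality argument from \cite{Kat62,Lio}. If
$\dom(L^{1/2})\subseteq\dom(S)$, then $\dom(S)\subseteq\dom((L^*)^{1/2})$. In
fact, let $v\in\dom(S)$, $w\in\dom(L^{1/2})$ and $u:=L^{-1/2}w$. The closed
graph theorem gives $\|Su\|\le C\|w\|$, and hence
$|\langle L^{1/2}w,v\rangle|=|\langle BSu,Sv\rangle|\le C\|w\|\|Sv\|$.
\end{remark}

\begin{lemma}\label{l-G}
Let $XY$ be a factorization as above and let $P_jXYP_j=P_jBP_j$ for some $j$.
Then
\begin{equation}\label{e-G}
G_j=Y^{-1}P_jX^{-1}\qquad\text{and}\qquad Q_jG_j=(Q_jY^{-1}Q_j)\,Q_jX^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $Y^{-1}P_jX^{-1}$ has its range in $P_jH$, and
\[
(P_jBP_j)Y^{-1}P_jX^{-1}=P_jXP_jX^{-1}=P_jXX^{-1}=P_j .
\]
This proves the first identity. The second follows from $Q_jY^{-1}P_{j+1}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-criterion}]
We use Proposition~\ref{p-interpol} and the discrete $K$- and $J$-methods for
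the couple $(H,\dom(L))$, see \cite[Ch.~3]{BL}. Let $u\in\dom(S)$, $f:=Su$ and
$h_j:=Q_j\Pi_jf$.

Suppose $u=v+w$ with $w\in\dom(L)$. Then $v\in\dom(S)$, and
\[
Q_j\Pi_jSv=Q_jSv+Q_j\Pi_j(1-P_j)Sv,\qquad \Pi_jSw=G_jP_jS^{-1}Lw.
\]
Hence $\|h_j\|\le C(2^j\|v\|+2^{-j}\|Lw\|)$. Taking the infimum, we get
$\|h_j\|\le C2^jK(4^{-j},u)$, which gives the first inequality in
\eqref{e-norm}.

Conversely, put $u_j:=S^{-1}(1-\Pi_{j+1})h_j$. Since $\Pi_jf-h_j\in P_{j+1}H$,
we obtain from \eqref{e-Pi} that $Su_j=\Pi_jf-\Pi_{j+1}f$. Consequently,
$u=\sum_ju_j$. We have $Su_j\in P_jH$ and $BSu_j\in(1-P_{j+1})H$. Therefore
$u_j\in\dom(L)$ and
\[
\|u_j\|\le C2^{-j}\|h_j\|,\qquad\|Lu_j\|\le C2^j\|h_j\|.
\]
This means $2^jJ(4^{-j},u_j)\le C\|h_j\|$. Thus $u\in\dom(L^{1/2})$ whenever
$\sum_j\|h_j\|^2<\infty$, and the second inequality in \eqref{e-norm} holds.

i) $\Rightarrow$ iii). By \eqref{e-norm} and the closed graph theorem, $W_B$ is
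bounded and bounded from below. It is lower triangular, because $\Pi_jf=f$ for
$f\in P_kH$ and $j\le k$. Let $h\in Q_jH$ and $g:=(1-\Pi_{j+1})h\in P_jH$. For
$k\le j$ one has $Q_k\Pi_kg=Q_kg=Q_kh$, and for $k>j$ one has $\Pi_kg=0$. Hence
$W_Bg=h$. So $W_B$ has dense range and is invertible, \eqref{e-Winv} holds, and
$W_B^{-1}$ is lower triangular. For $X:=BW_B^{-1}$ we get $P_{j+1}XQ_j=0$ from
\eqref{e-Pi} and \eqref{e-Winv}, while $Q_jX^{-1}=Q_jG_j$ vanishes on
$(1-P_j)H$. Thus $X^{\pm1}$ are upper triangular.

iii) $\Rightarrow$ ii). By \eqref{e-G} we have
$\|Q_j\Pi_jf\|\le\|Y^{-1}\|\|Q_jX^{-1}Bf\|$, so $W_B$ is bounded. The same
applies to the factorization $B^*=Y^*X^*$.

ii) $\Rightarrow$ i). By \eqref{e-norm}, $\dom(S)$ embeds continuously into the
domains of $L^{1/2}$ and $(L^*)^{1/2}$. For $u\in\dom(L)$ this yields
\[
\gamma\|Su\|^2\le|\langle L^{1/2}u,(L^*)^{1/2}u\rangle|\le C\|L^{1/2}u\|\|Su\|.
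\]
As $\dom(L)$ is a core for $L^{1/2}$, also $\dom(L^{1/2})\subseteq\dom(S)$.
\end{proof}

\begin{corollary}\label{c-band}
If $B$ has band width $b$, then it is factorizable, and the factors from
Theorem~\ref{t-criterion} have band width $b$.
\end{corollary}

\begin{proof}
We have $Q_j\Pi_j=Q_j+Q_jG_jB(P_{j-b}-P_j)$. Hence $W_B$ has band width $b$ and
bounded entries, so it is bounded. The same is true for $W_{B^*}$. By
\eqref{e-Winv}, the range of $XQ_j$ lies in $BP_jH\subseteq P_{j-b}H$.
\end{proof}

\section{The square root property for $A$}\label{sec-pos}

We return to the operators $S$ and $B$ from \eqref{e-B} and prove two
sufficient conditions. The first one concerns $\theta$, the second one $\mu$.

\begin{theorem}\label{t-rational}
Let $G=\Z^d$ and $\theta$ be rational, or let $G=\R^d$ and $\theta=0$. Then $A$
has the square root property for every elliptic $\mu\in\cM^{d\times d}$.
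\end{theorem}

\begin{theorem}\label{t-loglog}
Let $G$ and $\theta$ be arbitrary, and let $\mu\in\cL(\mathbf H)$ be elliptic
with
\begin{equation}\label{e-loglog}
\limsup_{t\to0}\ \omega_\mu(t)\log\log(1/t)<\infty.
\end{equation}
Then $A$ has the square root property.
\end{theorem}

The first theorem is only a translation of the commutative result.

\begin{proof}[Proof of Theorem~\ref{t-rational}]
For $G=\R^d$, $\theta=0$ we apply the Fourier transform and
Proposition~\ref{p-kato}. Let $G=\Z^d$, and choose an integer $N\ge1$ such that
the entries of $N\theta$ are even integers. Then every $U_\eta$, and hence every
element of $\cM$, commutes with the shifts $f\mapsto f(\cdot-Nm)$, $m\in\Z^d$.
Write $\xi=Nm+\nu$ with $\nu\in\{0,\dots,N-1\}^d$ and form Fourier series with
respect to $m$. This identifies $H$ with $L^2(\T^d;\C^n)$, $n=N^d$, and $H^1$
with $H^1(\T^d;\C^n)$. The elements of $\cM$ become multiplications by bounded
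matrix functions. The $l$-th component of $\nabla$ becomes
$N\partial/\partial x_l+\ii\nu_l$, where $\nu_l$ is a constant diagonal matrix.
So Proposition~\ref{p-kato} applies to $A+1$.
\end{proof}

\subsection{Gaussian elimination}
We need two lemmas on perturbations of the identity. The notions of
Section~\ref{sec-factor} will also be used on sums of consecutive spaces $Q_jH$.

Let $H'\oplus H''$ be such a sum, where $H'$ contains the lower indices. Let
$F=(F_{mn})_{m,n=1}^2$ be an operator on it with $\|F\|\le\epsilon\le\frac12$.
Then
\begin{equation}\label{e-gauss}
1+F=\begin{pmatrix}1&F_{12}(1+F_{22})^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}1+\widetilde F&0\\0&1+F_{22}\end{pmatrix}
\begin{pmatrix}1&0\\(1+F_{22})^{-1}F_{21}&1\end{pmatrix},
\end{equation}
where $\widetilde F:=F_{11}-F_{12}(1+F_{22})^{-1}F_{21}$. The left factor and
its inverse are upper triangular, and the right factor and its inverse are
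lower triangular. All four differ from $1$ by at most $2\epsilon$ in norm. It is
essential that the Schur complement is not larger than $F$:
\begin{equation}\label{e-schur}
\|\widetilde F\|\le\epsilon .
\end{equation}
To see this, take $x\in H'$ and $y:=-(1+F_{22})^{-1}F_{21}x$. Then
$F(x,y)=(\widetilde Fx,-y)$, and therefore
$\|\widetilde Fx\|^2+\|y\|^2\le\epsilon^2(\|x\|^2+\|y\|^2)$.

\begin{lemma}\label{l-finite}
Let $F$ act on a sum of at most $2^m$ consecutive spaces $Q_jH$, and let
$\|F\|\le\epsilon\le\frac12$. Then $1+F$ has a factorization $XY$ with
$\|X^{\pm1}\|,\|Y^{\pm1}\|\le(1+2\epsilon)^{m+1}$.
\end{lemma}

\begin{proof}
For $m=0$ take $X=1+F$ and $Y=1$. For $m\ge1$ split the sum into two parts with
at most $2^{m-1}$ summands each and use \eqref{e-gauss}. By \eqref{e-schur},
the induction hypothesis applies to both diagonal blocks with the same
$\epsilon$.
\end{proof}

\begin{lemma}\label{l-infinite}
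Put $J_n:=2^{2^n}$ and $\epsilon_n:=M2^{-n}$ with some $M>0$, and let $n_0\ge0$
satisfy $\epsilon_{n_0}\le\frac12$. Suppose that $F\in\cL(H)$ and that
$F_n:=P_{J_n}FP_{J_n}$ satisfies $\|F_n\|\le\epsilon_n$ for all $n\ge n_0$. Then
$1+F_{n_0}$ is factorizable.
\end{lemma}

\begin{proof}
Apply \eqref{e-gauss} to $F_n$ with $H'=H_n:=(P_{J_n}-P_{J_{n+1}})H$ and
$H''=P_{J_{n+1}}H$. Extend the outer factors by the identity and the Schur
complement by zero. This gives $1+F_n=X_n(1+\widetilde F_n+F_{n+1})Y_n$ on $H$.
Since $X_n\widetilde F_kY_n=\widetilde F_k$ for $k<n$, induction yields
\[
1+F_{n_0}=X_{n_0}\cdots X_n\Bigl(1+\sum_{k=n_0}^n\widetilde F_k+F_{n+1}\Bigr)
Y_n\cdots Y_{n_0}.
\]
As $\sum_n\epsilon_n<\infty$, both products and their inverses converge in
norm, and the limits are again triangular. It remains to factorize the block
diagonal operator $1+\sum_k\widetilde F_k$. The space $H_k$ has less than
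$2^{2^{k+1}}$ summands, and $\|\widetilde F_k\|\le\epsilon_k$. By
Lemma~\ref{l-finite}, the $k$-th block has factors which, together with their
inverses, are bounded by
\[
(1+2M2^{-k})^{2^{k+1}+1}\le\e^{6M}.
\]
So we may form the direct sums of these factors.
\end{proof}

\subsection{Proof of Theorem~\ref{t-loglog}}
We first show that $B$ is almost tridiagonal at high frequencies. Let $\cD(Z)$
be the part of $Z$ which consists of the entries with $|j-k|\le1$; then
$\|\cD(Z)\|\le3\|Z\|$. Choose a Schwartz function $\varphi$ with integral $1$
whose Fourier transform is supported in the unit ball, and put
\[
B^{(r)}:=\int_{\R^d}\varphi(s)\,\alpha_{s/r}B\alpha_{-s/r}\,\dd s,\qquad r>0,
\]
in the strong sense. The translations commute with $S$ and $\rho$, so
$\omega_B\le\omega_\mu$. Subadditivity then gives
$\|B-B^{(r)}\|\le C\omega_\mu(1/r)$.

If $f,g\in H$ have compact supports, then the spectrum of the function
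$s\mapsto\langle B\alpha_{-s}f,\alpha_{-s}g\rangle$ lies in the difference set of
these supports. Hence $\langle B^{(r)}f,g\rangle=0$ if their distance exceeds
$r$. For $k,l\ge j$ with $|k-l|\ge2$, the shells
$\{2^k\le\langle\xi\rangle<2^{k+1}\}$ and $\{2^l\le\langle\xi\rangle<2^{l+1}\}$
have distance at least $2^{j+1}$. Thus $P_jB^{(2^j)}P_j$ has band width $1$, and
\eqref{e-loglog} implies
\begin{equation}\label{e-tri}
\|P_j(B-\cD(B))P_j\|\le4\|B-B^{(2^j)}\|\le C/\log j,\qquad j\ge2.
\end{equation}

By \eqref{e-tri}, the operator $B_0:=(1-P_{j_0})+P_{j_0}\cD(B)P_{j_0}$ is
coercive if $j_0$ is large. Corollary~\ref{c-band} provides a factorization
$B_0=X_0Y_0$. Put $F:=X_0^{-1}(B-B_0)Y_0^{-1}$, so that $B=X_0(1+F)Y_0$.
Triangularity gives
\[
P_jFP_j=P_jX_0^{-1}\,P_j(B-\cD(B))P_j\,Y_0^{-1}P_j,\qquad j\ge j_0 .
\]
In view of \eqref{e-tri}, Lemma~\ref{l-infinite} applies with some $M$ and every
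large $n_0$. With $J:=J_{n_0}$ we conclude that $X_0(1+P_JFP_J)Y_0$ has a
factorization $XY$. Again by triangularity, $P_jXYP_j=P_jBP_j$ for all $j\ge J$.
So Lemma~\ref{l-G} yields
\[
\sum_{j\ge J}\|Q_j\Pi_jf\|^2\le\|Y^{-1}\|^2\|X^{-1}Bf\|^2 .
\]
The finitely many terms with $j<J$ are bounded as well, so $W_B$ is bounded.
Since $\mu^*$ satisfies the same hypotheses, $W_{B^*}$ is bounded, too. Now
Theorem~\ref{t-criterion} gives the assertion. \qed

\section{Failure of the square root property}\label{sec-neg}

We now show that neither the hypothesis on $\theta$ in Theorem~\ref{t-rational}
nor the modulus in Theorem~\ref{t-loglog} can be relaxed.

\begin{assumption}\label{a-bad}
$\omega$ is a modulus, and one of the following conditions holds.
\begin{itemize}
\item[a)] $G=\Z^d$, $\theta$ is not rational, and
$\lim_{t\to0}\omega(t)\log\log(1/t)=\infty$.
\item[b)] Either $G=\Z^d$ and some entry of $\theta$ is neither rational nor a
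Liouville number, or $G=\R^d$ and $\theta\neq0$. Moreover,
$\limsup_{t\to0}\omega(t)\log\log(1/t)=\infty$.
\end{itemize}
\end{assumption}

\begin{theorem}\label{t-fail}
Let Assumption~\ref{a-bad} be satisfied. Let $\mathcal X$ be the Banach space
$(\cC^\omega)^{d\times d}$ or its subspace of scalar coefficients, and let
$\mathcal E$ be the open set of elliptic elements of $\mathcal X$. Then for all
$\mu$ in a dense $G_\delta$ subset of $\mathcal E$ one has
\[
H^1\not\subseteq\dom(A_\mu^{1/2})\qquad\text{and}\qquad
\dom(A_\mu^{1/2})\not\subseteq H^1 .
\]
\end{theorem}

Selfadjoint operators always have the square root property. For them the
defect appears in the dependence on the coefficient.

\begin{theorem}\label{t-perturb}
Under Assumption~\ref{a-bad} there is a selfadjoint $x\in\cC^\omega$ such that
the selfadjoint operators $L_t:=1-\nabla\cdot(1+tx)\nabla$, defined for small
real $t$, satisfy
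\[
\lim_{t\to0}\ |t|^{-1}\,\|L_t^{1/2}-L_0^{1/2}\|_{H^1\to H}=\infty .
\]
\end{theorem}

Taking $\omega\equiv1$ in Theorem~\ref{t-fail} and adding
Theorem~\ref{t-rational}, we obtain the result announced in the introduction.

\begin{corollary}\label{c-dicho}
The square root property holds for all elliptic $\mu\in\cM^{d\times d}$ if and
only if $\theta$ is rational, in case of $\T^d_\theta$, and if and only if
$\theta=0$, in case of $\R^d_\theta$.
\end{corollary}

\subsection{Coefficients with large triangular part}
For $Z\in\cL(H)$ let $\cT(Z):=\sum_jQ_jZ(1-P_j)$ be the part of $Z$ strictly
below the diagonal. As before, we put $\|\cT(Z)\|:=\infty$ if this is not a
bounded operator. For a scalar coefficient $x$ we write $K_x:=\rho^*x\rho$.

\begin{lemma}\label{l-tower}
Let $r\in\left]0,1\right]$ be such that $re_2\in G$, and put
$\beta:=r\theta_{12}$. Let $q$ be a sufficiently large integer with
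\begin{equation}\label{e-separ}
\dist(j\beta,\Z)\ge\frac1{2q}\qquad\text{for }0<j<q .
\end{equation}
Then there is an element $x$, belonging to $\cC^\omega$ for every modulus
$\omega$, with
\[
\|x\|\le1,\qquad\omega_x(t)\le8^qt,\qquad\|\cT(K_x)\|\ge c\log q .
\]
The constant $c$ and the required size of $q$ are absolute.
\end{lemma}

\begin{proof}
Put $U:=U_{e_1}$ and $V:=U_{re_2}$, so that $UV=\e^{2\pi\ii\beta}VU$. For a
smooth, $1$-periodic function $g$ let $g[U]:=\sum_m\hat g(m)U^m$. This is the
functional calculus of $U$, and
\begin{equation}\label{e-rot}
g[U]V^j=V^jg(\cdot+j\beta)[U].
\end{equation}
Fix $\chi_0\in C_0^\infty(\left]-\frac14,\frac14\right[)$ with $0\le\chi_0\le1$,
$\chi_0\not\equiv0$, and let $\chi$ be the periodization of $\chi_0(q\,\cdot)$.
We define
\[
\lambda_j:=3\cdot2^{q+j-1},\qquad w_j:=V^j\chi[U]U^{\lambda_j},\qquad
j=1,\dots,q.
\]
By \eqref{e-separ}, $\chi\,\chi(\cdot+j\beta)=0$ for $0<|j|<q$. Hence
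\eqref{e-rot} gives
\begin{equation}\label{e-orth}
w_j^*w_k=\delta_{jk}\,\chi^2[U].
\end{equation}
In particular, the row $(w_1,\dots,w_q)$ is a contraction. Let
$E_{jk}:=\frac1{\pi(j-k)}$ for $j\ne k$ and $E_{jj}:=0$. By Hilbert's
inequality, $E$ is a contraction on $\C^q$. Thus
\[
x:=\sum_{j,k=1}^qE_{jk}\,w_jw_k^*
\]
satisfies $\|x\|\le1$.

Next we estimate the modulus of continuity. The series
$w_j=\sum_m\hat\chi(m)V^jU^{m+\lambda_j}$ converges in every $\cC^\omega$. Since
$\sum_m|\hat\chi(m)|\le C$ and $\sum_m|m\hat\chi(m)|\le Cq$, we have
$\omega_{w_j}(t)\le C4^qt$. So $\omega_x(t)\le Cq^24^qt\le8^qt$ for large $q$.

It remains to test $\cT(K_x)$. Take a unit vector $\Omega\in H$ which is
supported in $\{|\xi|<\frac12\}$. The vectors $U^m\Omega$ have disjoint supports,
so $\langle g[U]\Omega,\Omega\rangle=\int_0^1g$. Put
$\kappa:=(\int_0^1\chi^2)^{1/2}$ and $f_j:=\kappa^{-1}w_j\Omega$. By
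\eqref{e-orth} these are unit vectors, and
\begin{equation}\label{e-entries}
\langle xf_k,f_j\rangle=\sigma E_{jk}\qquad\text{with}\qquad
\sigma:=\int_\R\chi_0^4\Big/\int_\R\chi_0^2 .
\end{equation}
For fixed $j$ the unit vectors $V^jU^{m+\lambda_j}\Omega$ have disjoint
supports, contained in $\{|\xi-\lambda_je_1|\le|m|+q+1\}$. With
$\delta_j(\xi):=1+|\xi-\lambda_je_1|$ we therefore get
\begin{equation}\label{e-conc}
\|\delta_jf_j\|^2\le\kappa^{-2}\sum_m(|m|+q+2)^2|\hat\chi(m)|^2\le Cq^2 .
\end{equation}
The operator $\rho Q_{q+j}$ is the multiplication by a vector field $\rho_j$
with $|\rho_j|\le1$, and we claim that
\begin{equation}\label{e-symbol}
|\rho_j(\xi)-e_1|\le4\cdot2^{-q-j}\delta_j(\xi).
\end{equation}
This is trivial if $\delta_j(\xi)\ge2^{q+j-1}$. Otherwise we use
$|\langle\xi\rangle-\lambda_j|\le\delta_j(\xi)$. It shows that
$2^{q+j}<\langle\xi\rangle<2^{q+j+1}$, so that
$\rho_j(\xi)=\xi/\langle\xi\rangle$, and that
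$|\xi-\langle\xi\rangle e_1|\le2\delta_j(\xi)$. This proves \eqref{e-symbol}.

Put $g_j:=Q_{q+j}f_j$. From \eqref{e-conc} and \eqref{e-symbol} we obtain
$\|\rho g_j-f_je_1\|\le Cq2^{-q}$. Together with \eqref{e-entries} this gives
\[
|\langle K_xg_k,g_j\rangle-\sigma E_{jk}|\le Cq2^{-q}.
\]
The vector $g:=\sum_jg_j$ satisfies $\|g\|^2\le q$, and
\[
|\langle\cT(K_x)g,g\rangle|=\Bigl|\sum_{j>k}\langle K_xg_k,g_j\rangle\Bigr|
\ge\frac\sigma\pi\sum_{n=1}^{q-1}\frac{q-n}n-Cq^32^{-q}\ge c\,q\log q .\qedhere
\]
\end{proof}

\begin{corollary}\label{c-unbounded}
Under Assumption~\ref{a-bad} one has
$\sup\{\|\cT(K_x)\|:x\in\cC^\omega,\ \|x\|_\omega\le1\}=\infty$.
\end{corollary}

\begin{proof}
After renumbering the coordinates, the entry of $\theta$ to which the
assumption refers is $\theta_{12}$. For $G=\Z^d$ take $r=1$. For $G=\R^d$ choose
$r\in\left]0,1\right]$ such that $\beta=r\theta_{12}$ is a quadratic irrational.
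The denominators $q_n$ of the convergents of $\beta$ satisfy \eqref{e-separ},
because
\[
\dist(j\beta,\Z)\ge\dist(q_{n-1}\beta,\Z)>(q_n+q_{n-1})^{-1}
\]
for $0<j<q_n$ and large $n$, see \cite{Khi}. Let $x_n$ be the corresponding
elements from Lemma~\ref{l-tower}. Then $\omega_{x_n}(t)\le\min\{2,8^{q_n}t\}$.
Since $\omega$ is nondecreasing and $\omega(t)/t$ is nonincreasing, it follows
that $\|x_n\|_\omega\le C/\omega(8^{-q_n})$. Hence
\[
\|\cT(K_{x_n})\|/\|x_n\|_\omega\ge c\,\omega(8^{-q_n})\log q_n .
\]
In case a) the right hand side tends to infinity. In case b), $\beta$ is not a
Liouville number, so $\log q_{n+1}\le C\log q_n$ for large $n$. For
$8^{-q_{n+1}}<t\le8^{-q_n}$ this gives
$\omega(t)\log\log(1/t)\le C\omega(8^{-q_n})\log q_n$. Thus the right hand side
is again unbounded.
\end{proof}

\subsection{Proof of the two theorems}

\begin{proof}[Proof of Theorem~\ref{t-fail}]
Let $\mathcal E_n$ be the set of $\mu\in\mathcal E$ for which the operator $B$
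from \eqref{e-B} satisfies $\|W_B\|\le n$. Each $\Pi_j$ depends holomorphically
on $\mu\in\mathcal E$, so $\mathcal E_n$ is closed in $\mathcal E$. By
Theorem~\ref{t-criterion} and the uniform boundedness principle,
$H^1\subseteq\dom(A_\mu^{1/2})$ holds exactly for
$\mu\in\bigcup_n\mathcal E_n$. By Remark~\ref{r-dual}, the opposite inclusion
implies $\mu^*\in\bigcup_n\mathcal E_n$. The map $\mu\mapsto\mu^*$ is a
homeomorphism of $\mathcal E$. So, by Baire's theorem, it suffices to show that
no $\mathcal E_n$ has interior points.

Assume the contrary. Then there are $\mu_0\in\mathcal E$ with polynomial entries
and $\delta>0$ such that $\mu_0+zx\in\mathcal E_n$ for all $|z|\le\delta$ and all
scalar $x\in\cC^\omega$ with $\|x\|_\omega\le1$. From now on $B$, $G_j$ and
$\Pi_j$ refer to $\mu_0$. A polynomial moves supports in $G$ only by a bounded
distance, so $B$ has finite band width $b$. Let $B=XY$ be the factorization
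from Corollary~\ref{c-band}. By \eqref{e-Winv} we have $Q_jY^{-1}Q_j=Q_j$, so
\eqref{e-G} gives
\begin{equation}\label{e-base}
Q_jG_j=Q_jX^{-1},\qquad1-\Pi_j=Y^{-1}(1-P_j)Y .
\end{equation}

The coefficient $\mu_0+zx$ corresponds to the operator $B+zK_x$. At $z=0$, the
inverse of its $j$-th compression has the derivative $-G_jK_xG_j$. Hence its
$j$-th projection has the derivative $G_jK_x(1-\Pi_j)$. With
$Z:=X^{-1}K_xY^{-1}$, the identities \eqref{e-base} yield
\[
Q_jG_jK_x(1-\Pi_j)=Q_jZ(1-P_j)Y .
\]
We apply Cauchy's estimate to the partial sums of the series for $W_{B+zK_x}$,
which are bounded by $n$, and obtain
\begin{equation}\label{e-cauchy}
\|\cT(Z)Y\|\le n/\delta .
\end{equation}

Now we remove the factors $X$ and $Y$. Write
\[
K_x=X\cT(Z)Y+X(Z-\cT(Z))Y .
\]
Since $X$ is upper triangular, $Y$ is lower triangular and both have band width
$b$, the entry $(j,k)$ of the first summand vanishes for $j<k-b$, and that of
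the second vanishes for $j>k+b$. Consequently, the array $\cT(K_x)-X\cT(Z)Y$ has
band width $b$. Its entries are bounded by $\|K_x\|+\|X\cT(Z)Y\|$. By
\eqref{e-cauchy}, $\|\cT(K_x)\|$ is therefore bounded independently of $x$. This
contradicts Corollary~\ref{c-unbounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-perturb}]
We apply the uniform boundedness principle to the partial sums of $\cT(K_x)$.
By Corollary~\ref{c-unbounded} there is $x\in\cC^\omega$ with
$\|\cT(K_x)\|=\infty$. Passing to its real or imaginary part, we may assume
$x=x^*$.

Put $Z_t:=t^{-1}(L_t^{1/2}-S)S^{-1}\in\cL(H)$, and note that $L_0^{1/2}=S$.
Suppose that $\|Z_t\|\le C$ along a sequence $t\to0$. Let $Z$ be a cluster point
of this sequence in the weak operator topology. From
$\|L_t^{1/2}u\|^2=\langle(1+tK_x)Su,Su\rangle$ we get
$Z_t+Z_t^*+tZ_t^*Z_t=K_x$, and thus $Z+Z^*=K_x$. Moreover, $Z_tS$ is symmetric on
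$H^1$, and hence so is $ZS$. This gives
\[
|\langle ZQ_kf,Q_jg\rangle|=|\langle S^{-1}Q_kf,ZSQ_jg\rangle|
\le2^{j-k+1}\|Z\|\|f\|\|g\|.
\]
So the diagonals of $Z$ with $j\le k$ form an absolutely convergent series in
$\cL(H)$. It follows that $\cT(Z)$ and $\cT(Z^*)$ are bounded. Their sum is
$\cT(K_x)$, which is a contradiction.
\end{proof}

\section{Examples}\label{sec-ex}

\begin{example}
Consider $\T^d_\theta$ with non-rational $\theta$, or $\R^d_\theta$ with
$\theta\ne0$. Let $\tau>0$ and let $\omega$ be a modulus which equals
$(\log\log(1/t))^{-\tau}$ for small $t$. If $\tau\ge1$, all elliptic
coefficients with entries in $\cC^\omega$ lead to the square root property. If
$\tau<1$, the generic one does not. For the matrices $\theta$ in
Assumption~\ref{a-bad}~b), and hence for almost all $\theta$, every modulus is
covered: it guarantees the square root property if and only if
$\omega(t)\log\log(1/t)$ stays bounded as $t\to0$.
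\end{example}

\begin{example}
Theorem~\ref{t-loglog} is not restricted to left multiplications. It applies to
elliptic $\mu$ whose entries are finite sums of two-sided multiplications
$u\mapsto aub$, provided that all $a,b\in\cM$ have a modulus of continuity as
in \eqref{e-loglog}.
\end{example}

\begin{example}
The constants in Theorem~\ref{t-rational} grow with the denominator. Let
$G=\Z^2$ and $\theta_{12}=p/q$ in lowest terms, with $q$ large. Then
\eqref{e-separ} holds, and we take $x$ from Lemma~\ref{l-tower}. As in the proof
of Theorem~\ref{t-fail}, the derivative of $W_{1+zK_x}$ at $z=0$ is $\cT(K_x)$.
By Cauchy's estimate and \eqref{e-norm}, there is a smooth scalar coefficient
$\mu=1+zx$ with $\|\mu-1\|\le\frac12$ and
$\|(A_\mu+1)^{1/2}\|_{H^1\to H}\ge c\log q$.
\end{example}

\section{Concluding Remarks}\label{sec-rem}

\begin{remark}
The operator $L=A+1$ also acts on the antidual $H^{-1}$ of $H^1$, with the
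domain $H^1$. If it has bounded imaginary powers there, then
$L^{-1/2}H^{-1}=[H^{-1},H^1]_{1/2}=H$, and consequently $L^{-1/2}H=H^1$. So the
operators from Theorem~\ref{t-fail} do not have bounded imaginary powers on
$H^{-1}$, although they have them on $H$.
\end{remark}

\begin{remark}
If all irrational entries of $\theta$ are Liouville numbers, our results on
$\T^d_\theta$ do not cover those moduli for which $\omega(t)\log\log(1/t)$ is
unbounded without tending to infinity. We also have not determined the exact
growth of the constants for $\theta_{12}=p/q$.
\end{remark}

\begin{remark}
We have worked in $L^2$ throughout. For selfadjoint, merely bounded $\mu$ one
may ask whether $\|A^{1/2}u\|$ and $\|\nabla u\|$ are comparable in the
noncommutative $L^p$ norms, at least for $p$ close to $2$. Our examples do not
exclude this, and we leave the question open.
\end{remark}

\begin{thebibliography}{99}

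\bibitem{AHLMT} P.~Auscher, S.~Hofmann, M.~Lacey, A.~McIntosh,
Ph.~Tchamitchian, \emph{The solution of the Kato square root problem for second
order elliptic operators on $\R^n$}, Ann. of Math. 156 (2002), 633--654.

\bibitem{AHMT} P.~Auscher, S.~Hofmann, A.~McIntosh, Ph.~Tchamitchian,
\emph{The Kato square root problem for higher order elliptic operators and
systems on $\R^n$}, J. Evol. Equ. 1 (2001), 361--385.

\bibitem{BM} L.~Bandara, A.~McIntosh, \emph{The Kato square root problem on
vector bundles with generalised bounded geometry}, J. Geom. Anal. 26 (2016),
428--462.

\bibitem{BL} J.~Bergh, J.~L\"ofstr\"om, \emph{Interpolation spaces. An
introduction}, Springer, 1976.

\bibitem{Con} A.~Connes, \emph{$C^*$-alg\`ebres et g\'eom\'etrie
diff\'erentielle}, C. R. Acad. Sci. Paris 290 (1980), 599--604.

\bibitem{GK} I.~C.~Gohberg, M.~G.~Krein, \emph{Theory and applications of
Volterra operators in Hilbert space}, Amer. Math. Soc., 1970.

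\bibitem{GJP} A.~M.~Gonz\'alez-P\'erez, M.~Junge, J.~Parcet, \emph{Singular
integrals in quantum Euclidean spaces}, Mem. Amer. Math. Soc. 272 (2021);
arXiv:1705.01081.

\bibitem{HLP} H.~Ha, G.~Lee, R.~Ponge, \emph{Pseudodifferential calculus on
noncommutative tori, II. Main properties}, arXiv:1803.03580.

\bibitem{HP} H.~Ha, R.~Ponge, \emph{Laplace--Beltrami operators on
noncommutative tori}, arXiv:1905.09048.

\bibitem{Kat61} T.~Kato, \emph{Fractional powers of dissipative operators},
J. Math. Soc. Japan 13 (1961), 246--274.

\bibitem{Kat62} T.~Kato, \emph{Fractional powers of dissipative operators, II},
J. Math. Soc. Japan 14 (1962), 242--248.

\bibitem{Khi} A.~Ya.~Khinchin, \emph{Continued fractions}, University of
Chicago Press, 1964.

\bibitem{KP} S.~Kwapie\'n, A.~Pe{\l}czy\'nski, \emph{The main triangle
projection in matrix spaces and its applications}, Studia Math. 34 (1970),
43--68.

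\bibitem{Lio} J.-L.~Lions, \emph{Espaces d'interpolation et domaines de
puissances fractionnaires d'op\'erateurs}, J. Math. Soc. Japan 14 (1962),
233--241.

\bibitem{MP} A.~M{\aa}lqvist, D.~Peterseim, \emph{Localization of elliptic
multiscale problems}, Math. Comp. 83 (2014), 2583--2603.

\bibitem{MSX1} E.~McDonald, F.~Sukochev, X.~Xiong, \emph{Quantum
differentiability on quantum tori}, arXiv:1909.03659.

\bibitem{MSX2} E.~McDonald, F.~Sukochev, X.~Xiong, \emph{Quantum
differentiability on noncommutative Euclidean spaces}, arXiv:1909.03581.

\bibitem{McI72} A.~McIntosh, \emph{On the comparability of $A^{1/2}$ and
$A^{*1/2}$}, Proc. Amer. Math. Soc. 32 (1972), 430--434.

\bibitem{McI84} A.~McIntosh, \emph{Square roots of operators and applications
to hyperbolic PDEs}, Proc. Centre Math. Anal. Austral. Nat. Univ. 5 (1984),
124--136.

\bibitem{Mei} T.~Mei, \emph{Notes on matrix valued paraproducts}, Indiana Univ.
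Math. J. 55 (2006), 747--760.

\bibitem{NPTV} F.~Nazarov, G.~Pisier, S.~Treil, A.~Volberg, \emph{Sharp
estimates in vector Carleson imbedding theorem and for vector paraproducts},
J. Reine Angew. Math. 542 (2002), 147--171.

\bibitem{Owh} H.~Owhadi, \emph{Multigrid with rough coefficients and
multiresolution operator decomposition from hierarchical information games},
SIAM Rev. 59 (2017), 99--149.

\bibitem{Rie} M.~A.~Rieffel, \emph{$C^*$-algebras associated with irrational
rotations}, Pacific J. Math. 93 (1981), 415--429.

\end{thebibliography}

\end{document}
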